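\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Fc}{\mathscr F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Cotan}{Cotan}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Lyapunov exponents in all dimensions]{Lyapunov exponents of singular holomorphic foliations by curves in all dimensions}
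\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a holomorphic foliation by curves on a compact complex manifold of any dimension $n\ge2$, and an extremal positive $dd^c$-closed current $T$ directed by it. Suppose that

$\bullet$ at each singular point the eigenvalues are nonzero and no two have a positive ratio;

$\bullet$ the support of $T$ carries no directed positive closed current.

We prove that the holonomy cocycle is integrable, by a moment bound whose range is optimal for $n=2$. So $T$ has $n-1$ Lyapunov exponents. The smallest one is negative, and their sum is a ratio of two intersection numbers. If limits are taken in probability, this formula holds under much weaker assumptions. For a generic foliation of degree $d\geq 2$ on $\mathbb P^n$ the sum is $-(d+n)/(d-1)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\ge2$, not necessarily K\"ahler, with a Hermitian metric $g_X$. A foliation by curves $\Fc$ on $X$ is given by a holomorphic line bundle $\Tan(\Fc)$ and a morphism $\Tan(\Fc)\to\Tan(X)$. We assume that the zero set $E$ of this morphism is finite. The dual of $\Tan(\Fc)$ is $\Cotan(\Fc)$. The normal bundle $\Nor(\Fc)=\Tan(X)/\Tan(\Fc)$ is defined on $X\setminus E$, and its determinant extends to $X$ as $\det\Tan(X)\otimes\Cotan(\Fc)$. By $c_1(\Nor(\Fc))$ we mean the Chern class of this extension.

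Near $a\in E$ the foliation is generated by a vector field, whose linear part has eigenvalues $\lambda_1,\dots,\lambda_n$. The point $a$ is \emph{non-degenerate} if they are all nonzero. We call it \emph{non-nodal} if, in addition, no ratio $\lambda_j/\lambda_k$ with $j\ne k$ is a positive real number. Hyperbolic singularities, for which no such ratio is real, are non-nodal. Resonances are allowed, and linearizability is not required. When all singularities are non-nodal, let $\varkappa\in(0,\pi]$ be the smallest angle between two eigenvalues at the same singular point, and put
$$\gamma(\Fc):=\frac{\pi}{\pi-\varkappa}\in(1,\infty],$$
with $\gamma(\Fc):=\infty$ if $E$ is empty.

A \emph{harmonic current} is a nonzero positive $dd^c$-closed current $T$ of bidimension $(1,1)$ on $X$ which is directed by $\Fc$ on $X\setminus E$. A closed harmonic current is a \emph{foliation cycle}. We say that $T$ is \emph{extremal} if it spans an extremal ray of the cone of harmonic currents. For a line bundle $L$, we write $c_1(L)\cdot T$ for the value of $T$ on the Chern form of any smooth metric on $L$.

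Hyperbolic leaves carry the Poincar\'e metric $g_P$ of curvature $-1$. It defines the measure $\mu:=T\wedge g_P$ on $X\setminus E$, and its Laplacian generates the leafwise Brownian motion $(\omega_t)_{t\ge0}$. We start this motion with law $\mu/\|\mu\|$. The \emph{holonomy cocycle}
$$\Hc(\omega,t):\Nor(\Fc)_{\omega_0}\to\Nor(\Fc)_{\omega_t}$$
is the derivative of the holonomy along $\omega|_{[0,t]}$. Put $\log^\star:=1+|\log|$. Our starting point is the following result.

\begin{theorem}[Nguy\^en \cite{N1,N2}]\label{T:N}
Let $X$ be a projective surface and let $\Fc$ be Brody hyperbolic with hyperbolic singularities. Let $T$ be an extremal harmonic current without mass on invariant curves. Then $\log^\star\dist(\cdot,E)\in L^1(\mu)$, and almost surely
$$\frac1t\log\|\Hc(\omega,t)\|\longrightarrow\chi(T)=-\frac{c_1(\Nor(\Fc))\cdot T}{c_1(\Cotan(\Fc))\cdot T}.$$
Up to normalization, the denominator is $\|\mu\|$. If $\Fc$ has no foliation cycle, then $\chi(T)<0$.
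\end{theorem}

The two formulas and the negativity are Theorems A and B of \cite{N2}. That paper ends by asking whether they hold on K\"ahler surfaces. Problem 9.15 of \cite{N4} asks about the signs of the exponents in higher dimension, and whether the singularities need to be hyperbolic and linearizable. Before one can discuss signs, one has to know that the exponents exist. This is our first result.

\begin{theorem}[Theorem A]\label{T:A}
Assume that the singularities of $\Fc$ are non-nodal. Let $T$ be a harmonic current whose support carries no foliation cycle. Then the leaves in $\supp T$ are hyperbolic and
\begin{equation}\label{e:moment}
\int\big(\log^\star\dist(x,E)\big)^p\,d\mu(x)<\infty\qquad\text{for all } 1\le p<\gamma(\Fc).
\end{equation}
For the same $p$, the variables $\sup_{t\le1}\log^+\|\Hc(\omega,t)^{\pm1}\|$ are in $L^p$. If $T$ is extremal, there are real numbers $\chi_1\ge\dots\ge\chi_{n-1}$ such that the singular values of $\Hc(\omega,t)$ are almost surely $e^{\chi_jt+o(t)}$.

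If $n=2$ and $\gamma(\Fc)$ is finite and attained at a point of $\supp T$, then the integral \eqref{e:moment} diverges for $p=\gamma(\Fc)$.
\end{theorem}

The cohomological formulas need much less. In particular, they need neither Brody hyperbolicity nor integrability of the cocycle.

\begin{theorem}[Theorem B]\label{T:B}
Assume that the singularities of $\Fc$ are non-degenerate. Let $T$ be an extremal harmonic current such that
\begin{enumerate}
\item[(a)] the Lelong numbers of $T$ vanish on $E$;
\item[(b)] $T$-almost every leaf is hyperbolic.
\end{enumerate}
Then $\|\mu\|=2\pi\,c_1(\Cotan(\Fc))\cdot T$, and
\begin{equation}\label{e:sum}
\frac1t\log|\det\Hc(\omega,t)|\longrightarrow-\frac{c_1(\Nor(\Fc))\cdot T}{c_1(\Cotan(\Fc))\cdot T}\qquad\text{in probability.}
\end{equation}
Condition {\rm(a)} holds if the singularities are non-nodal and $T$ has no mass on invariant compact curves. Condition {\rm(b)} holds if $T$ is not closed. In the situation of Theorem A, the limit \eqref{e:sum} is $\chi_1+\dots+\chi_{n-1}$.
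\end{theorem}

The third result concerns signs. It involves the entropy $\mathsf h(T)\ge0$, defined in \eqref{e:entropy}, which vanishes exactly when $T$ is closed.

\begin{theorem}[Theorem C]\label{T:C}
\ \begin{enumerate}
\item Every extremal $T$ as in Theorem A satisfies $\chi_{n-1}\le-\mathsf h(T)/(2n-2)<0$.
\item If $\Fc$ has non-nodal singularities and no foliation cycle, then some extremal harmonic current satisfies $\chi_1+\dots+\chi_{n-1}<0$.
\item On some projective threefold there is a nonsingular foliation without foliation cycle having an extremal harmonic current with $\chi_1+\chi_2>0$.
\end{enumerate}
\end{theorem}

By (3), one cannot replace $\chi_{n-1}$ by $\chi_1$ in (1), nor ``some'' by ``every'' in (2). On projective space the sum does not depend on the current.

\begin{corollary}\label{C:Pn}
Let $\Fc$ be a foliation by curves of degree $d\ge2$ on $\mathbb P^n$, with non-nodal singularities and without invariant algebraic curve. Then Theorem A applies to every harmonic current, and every extremal one satisfies
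$$\chi_1+\dots+\chi_{n-1}=-\frac{d+n}{d-1}.$$
\end{corollary}

By Lins Neto and Soares \cite{LS}, these assumptions hold for a generic foliation of degree $d$. The case of hyperbolic singularities in $\mathbb P^2$ is in \cite{N2}.

\medskip

Let us compare these statements with earlier work. For hyperbolic singularities and in the absence of foliation cycles, Deroin, Dupont and Kleptsyn proved that $c_1(\Nor(\Fc))\cdot T>0$ on K\"ahler surfaces \cite{DDK1}. On algebraic surfaces they gave another proof of the cohomological formulas and showed that $T$ has transverse dimension $\mathsf h(T)/|\chi(T)|$ \cite{DDK2}. The latter work relies on the case $p=1$ of \eqref{e:moment}, which was obtained in \cite{N1} for projective surfaces. In higher dimension, the finiteness of $\mu$ is known \cite{DNS1,Bac,C2}. So is the vanishing of the Lelong number at linearizable weakly hyperbolic points, for currents without mass on the coordinate hyperplanes \cite{N3}; see also \cite{C1}. For nonsingular foliations, Theorem C(2) is due to Deroin and Kleptsyn \cite{DK}, after Baxendale \cite{Bax}. We know of no earlier integrability theorem for singular foliations in dimension $n\ge3$.

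Theorems B and C contain the two main theorems of \cite{N2}. Theorem A does not contain the whole integrability theorem of \cite{N1}, which allows foliation cycles in the support of $T$. See Remark \ref{R:open}.

The proof of Theorem A alternates between two estimates. The first is local. A superharmonic barrier bounds the mass of $T$ near a singular point by its concentration along the $n$ separatrices, at a fixed distance from the point. The examples of Dinh and Wu \cite{DW} show that local arguments alone cannot give \eqref{e:moment}. The second estimate is global, and bounds this concentration by the mass near $E$. Sullivan's duality \cite{Sul} provides a $1$-form whose integral grows linearly along a leafwise random walk, and hence decreases along the reversed walk. Reversed walks that start in a very thin tube all shadow walks in a single leaf, where such a decrease is exponentially unlikely. Each round of the two estimates gains almost one moment, until $\gamma(\Fc)$ is reached.

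This use of time reversal is inspired by Peyre's proof of the Carne--Varopoulos bound \cite{Pey}. The resulting estimate is a foliated analogue of the regularity theorems for stationary measures in \cite{GKM,Mon}, which are proved by an energy method. For Theorem B we use smooth metrics on the tangent and normal bundles and a limit theorem for leafwise $1$-forms, as in \cite{DDK2}. The new point there is that zero Lelong numbers suffice to control the martingale term. Theorem C(1) is an entropy inequality of the type introduced by Ledrappier \cite{Led}.

Section \ref{S:back} collects background material and Section \ref{S:local} contains the local estimate. Theorems A, B and C are proved in Sections \ref{S:int}, \ref{S:coh} and \ref{S:neg} respectively.

\smallskip\noindent{\bf Notation.} $\D$ is the unit disc and $\B$ is the unit ball of $\C^{n-1}$. The letter $c$ stands for positive constants which may change from line to line. We write $A\approx B$ if $c^{-1}B\le A\le cB$. A Hermitian metric and its fundamental form have the same name.

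\section{Background}\label{S:back}

From now on all singularities are non-degenerate.

\subsection{The flow metric and uniform flow boxes}

Near each $a\in E$ fix coordinates $z$ centered at $a$ and a generator $v$ of $\Fc$. Changing $g_X$ changes the logarithms of the singular values of $\Hc$ by bounded amounts, so we take $g_X$ Euclidean near $E$. Fix a smooth metric $g_0$ on the line bundle $\Tan(\Fc)$ with $|v|=1$ near $E$. Thus $g_0=|d\zeta|^2$ near $E$, where $\zeta$ is the complex time of $v$. The symbols $|\cdot|$, $\nabla$, $\Delta$, $dA$ refer to $g_0$ on the leaves, and an index $P$ refers to $g_P$. We write $*$ for the leafwise Hodge star on $1$-forms, so that $d{*}df=\Delta f\,dA$.

Fix a smooth function $u\ge1$ on $X\setminus E$ equal to $-\log\|z\|$ near $E$. Then $u\approx\log^\star\dist(\cdot,E)$, where the latter is read as $1$ if $E$ is empty. We have $|\nabla u|\le c$, and a direct computation gives, near $E$,
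\begin{equation}\label{e:u}
\Delta u\le0,\qquad|\nabla u|^2-\tfrac12\Delta u=\|v\|^2/\|z\|^2\approx1.
\end{equation}

Let $\hat g:=e^{2u}g_X$, with distance $\hat d$. On the leaves $\hat g\approx g_0$. Near $E$ the dilations are isometries of $\hat g$. They transform $v$ into the fields $r^{-1}v(rz)$, which converge on the shell $\{1/4\le\|z\|\le4\}$, as $r\to0$, to a field without zeros. Hence $X\setminus E$ has a countable atlas of holomorphic flow boxes $U_i\simeq\D\times\B$ with the following properties.
\begin{itemize}
\item The boxes of half size cover $X\setminus E$, and the charts extend to the boxes of double size.
\item In these charts $\hat g$ and $g_0$ are uniformly comparable to the Euclidean metrics. Their derivatives, and those of the coordinate changes, are uniformly bounded.
\item The number of boxes meeting $\{k\le u\le k+1\}$ is bounded independently of $k$.
\end{itemize}
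Let $\Sigma_x(r)$ be the image, under the exponential map of $\hat g$, of the ball of radius $r$ in the orthogonal complement of the leaf at $x$. Put $\Sigma_x:=\Sigma_x(r_0)$ for a small fixed $r_0$.

A leafwise path of $g_0$-length at most $\ell$, where $\ell\ge1$, is covered by a chain of $O(\ell)$ boxes. Therefore, for the metric $\hat g$,
\begin{equation}\label{e:hol}
\text{its holonomy is defined and $e^{c\ell}$-bi-Lipschitz on the transversal ball of radius $e^{-2c\ell}$.}
\end{equation}
Since $|\nabla u|\le c$, we also have $\log\|\Hc^{\pm1}\|\le c\ell$ along this path for the metric $g_X$.

\subsection{The Poincar\'e metric}

On hyperbolic leaves write $g_P=\rho^{-2}g_0$. The union of these leaves is a Borel set and $\rho$ is a Borel function \cite{DNS1}. We denote by $B(x,r)$ the Poincar\'e disc of radius $r$ in the universal cover $\widetilde L_x$ of the leaf through $x$. Points of $\widetilde L_x$ and their images in $X$ have the same name.

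\begin{lemma}\label{L:rho}
On hyperbolic leaves, $\rho\ge c^{-1}u$ and $|\nabla\log\rho|\le c$.
\end{lemma}

\begin{proof}
By Gronwall's inequality, the flow of $v$ through a point $x$ near $E$ is defined for $|\zeta|<c^{-1}u(x)$. The first bound follows from the Schwarz lemma, applied to this disc or, away from $E$, to a plaque. A plaque of uniform size centered at $x$ lifts to a univalent map $f:\D\to\D\simeq\widetilde L_x$ with $f(0)=0$. The Poincar\'e density is $2|f'|/(1-|f|^2)$. Its logarithmic gradient at $0$ has norm $|f''(0)/f'(0)|$, which is at most $4$ by Bieberbach's inequality.
\end{proof}

\subsection{Harmonic currents}

In the box $U_i$ a harmonic current has the form
$$T=\int h_\alpha\,[\D\times\{\alpha\}]\,d\nu_i(\alpha),$$
where $h_\alpha$ is positive harmonic and $h_\alpha(0)=1$ \cite[Proposition 2.3]{DNS1}. By Harnack's inequality on the double box, $h_\alpha\approx1$. On the universal cover of almost every leaf, the $h_\alpha$ continue to a positive harmonic function $h$, unique up to a constant factor. The field $\nabla\log h$ is well defined and bounded. The set $\supp T\setminus E$ is a union of leaves.

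On a transversal $\Sigma=\{(\zeta(\alpha),\alpha)\}$ the current induces the measure $T|_\Sigma:=h_\alpha(\zeta(\alpha))\,d\nu_i(\alpha)$. For a leafwise path put
$$J:=h(\text{end point})/h(\text{starting point}),$$
computed on the universal cover. This is the Jacobian of the holonomy with respect to the measures $T|_\Sigma$.

Let $m:=T\wedge g_0$, so that $\mu=\rho^{-2}m$. By Skoda's theorem \cite{Sko}, the mass of $T$ in $\{\|z\|<r\}$, divided by $r^2$, is nondecreasing in $r$. Its limit at $r=0$ is a fixed multiple of the Lelong number. So $T$ has no mass on $E$. As $g_0\approx e^{2u}g_X$ on leaves, the numbers $m\{k\le u\le k+1\}$ are bounded, and
\begin{equation}\label{e:lelong}
m\{u\le R\}=o(R)\iff\text{the Lelong numbers of $T$ vanish on $E$.}
\end{equation}
With Lemma \ref{L:rho} we also get
\begin{equation}\label{e:weak}
\|\nu_i\|\le c,\qquad T|_{\Sigma_x}(\Sigma_x)\le c,\qquad\mu\{u>R\}\le c/R.
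\end{equation}

We use two extension theorems for positive currents of bidimension $(1,1)$ and finite mass on $X\setminus E$. If such a current is $dd^c$-closed, so is its trivial extension to the compact manifold $X$ \cite[Lemma 2.5]{DNS1}. If it is closed, so is its trivial extension \cite{Sko}. In particular, the restriction of $T$ to a Borel union of leaves is harmonic or zero, and $T$ is closed exactly when $\nabla\log h=0$ almost everywhere.

\begin{lemma}\label{L:stokes}
Let $\psi\ge0$ be smooth on $X$ and let $f$ be a bounded Borel function near $\supp\psi$, both being constant near each point of $E$. Assume that along the leaves $f$ is superharmonic, or smooth with bounded Laplacian. Then
$$\int\psi\,\Delta f\,dm=\int f\,(\Delta\psi+2\nabla\psi\cdot\nabla\log h)\,dm.$$
In the superharmonic case, $\Delta f\,dA$ is understood as a measure on each plaque.
\end{lemma}

\begin{proof}
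If $f$ vanishes near $E$, use a partition of unity and Green's formula on the plaques. It remains to treat a function $f$ which is smooth on $X$. The field $f\nabla\psi$ has compact support in $X\setminus E$, so
$$\int f\nabla\psi\cdot\nabla\log h\,dm=-\int\operatorname{div}(f\nabla\psi)\,dm.$$
The two sides of the formula therefore differ by $\int\Delta(f\psi)\,dm$, which is zero since $dd^cT=0$.
\end{proof}

\subsection{Random walks and time reversal}

Assume that almost every leaf is hyperbolic, and normalize $T$ by $\|\mu\|=1$. A \emph{radial walk} is a Markov chain $\Xi=(x_0,\dots,x_N)$ on $\widetilde L_{x_0}$ whose transition density with respect to $dA_P$ depends only on the Poincar\'e distance. Brownian motion at the times $0,t,2t,\dots$ is an example. We write $\Pb_x,\Eb_x$ when $x_0=x$, and $\Pb,\Eb$ when $x_0$ has law $\mu$.

If $\overline\Xi$ is the reversed chain, then for every Borel function $F\ge0$,
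\begin{equation}\label{e:rev}
\Eb\,F(\overline\Xi)=\Eb\,[F(\Xi)J(\Xi)].
\end{equation}
Indeed, the space of chains is covered by countably many charts given by chains of flow boxes. In such a chart the law of $\Xi$ is $h_\alpha(x_0)\,d\nu_i(\alpha)$ times an expression in $x_0,\dots,x_N$ which is invariant under reversal. Multiplication by $J$ replaces $h_\alpha(x_0)$ by $h_\alpha(x_N)$.

The mean value property gives $\Eb_xJ=1$. So \eqref{e:rev} shows that $\mu$ is stationary. If $T$ is extremal, the stationary Brownian motion is ergodic. Indeed, a bounded function $f\ge0$ fixed by the diffusion satisfies $\Eb(f(\omega_1)-f(\omega_0))^2=0$, so it is constant on almost every leaf. Then $fT$ is $dd^c$-closed and $f$ is constant.

Harnack's inequality gives $|\nabla\log h|_P\le1$, and $\Delta_P\log h=-|\nabla\log h|_P^2$. The \emph{entropy} of $T$ is defined by the first of the following identities, and the second follows from It\^o's formula:
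\begin{equation}\label{e:entropy}
\mathsf h(T):=\int|\nabla\log h|_P^2\,d\mu,\qquad\Eb\log J(\omega|_{[0,t]})=-t\,\mathsf h(T).
\end{equation}

\section{Preliminary results}\label{S:local}

In this section the singularities are non-nodal and we work near one of them, $a$. The eigenvalues are distinct and no ratio is a positive integer. By the Briot--Bouquet theorem, each eigenline is tangent to a smooth invariant curve $t\mapsto\Gamma_j(t)$. After the change of coordinates $z\mapsto\sum\Gamma_j(z_j)$, these curves are the axes. Let $\Gamma$ be their union and put
$$s:=-\log\dist(\cdot,\Gamma)\in(0,\infty].$$

\subsection{Substitutes for linearizing coordinates}

For a linear field, the function $-|\lambda_k|^{-1}\log|z_k|$ has the unit gradient
$$e_k:=-|\lambda_k|^{-1}\nabla\re(\lambda_k\zeta).$$
Note that $e_j\cdot e_k\le\cos\varkappa$ for $j\ne k$. The next lemma provides functions with almost the same property in general.

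\begin{lemma}\label{L:dk}
For every $\eps>0$ there are continuous plurisuperharmonic functions $d_1,\dots,d_n$ near $a$, with values in $(0,\infty]$ and smooth where finite, with the following properties. If $D\le D'$ are the two smallest of their values, then $D\approx u$ and $D'\approx s$. Moreover, $|\nabla d_k-e_k|\le\eps$ wherever $d_k$ is finite and $d_k\le D'$.
\end{lemma}

\begin{proof}
Fix an integer $l>\Lambda:=\max|\lambda_j/\lambda_k|$. Let $\mathfrak m$ be the maximal ideal at $a$, and let $\mathcal J\subset\mathfrak m^2$ be the ideal of germs vanishing to order $l$ along every axis. It is a monomial ideal, it is stable under the derivation $v$, and its elements are $O(e^{-ls})$.

If $z^I\notin\mathcal J$, then $|I|-I_j<l$ for some $j$. So there is $l'\geq2$ such that $|\langle I,\lambda\rangle-\lambda_k|\ge c^{-1}|I|$ whenever $z^I\notin\mathcal J$ and $|I|\ge l'$. Write $v=v_0+v_1$, with $v_0$ linear and $v_1=O(\|z\|^2)$. On $(\mathfrak m^{l'}+\mathcal J)/\mathcal J$ consider the norms $\sum_{z^I\notin\mathcal J}|f_I|r^{|I|}$. For these norms the operator $v_1(v_0-\lambda_k)^{-1}$ has norm $O(r)$. By a Neumann series, $v-\lambda_k$ is surjective on this space of germs.

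In the finite-dimensional space $\mathfrak m/(\mathfrak m^{l'}+\mathcal J)$, project $z_k$ to the generalized $\lambda_k$-eigenspace of $v$. Using the surjectivity just proved, correct the result by an element of $\mathfrak m^{l'}$. We obtain a germ $f_k=z_k+O(\|z\|^2)$ and an integer $q$ with $(v-\lambda_k)^qf_k\in\mathcal J$. For small $\delta>0$ put
$$F_k:=\big(\delta^{-i}(v-\lambda_k)^if_k\big)_{0\le i<q},\qquad d_k:=-|\lambda_k|^{-1}\log\|F_k\|.$$
Then
\begin{equation}\label{e:Fk}
\|vF_k-\lambda_kF_k\|\le\delta\|F_k\|+O(e^{-ls}).
\end{equation}

For $j\ne k$, the operator $v-\lambda_k$ is injective on germs of functions on the $j$-th axis, because $\lambda_k\notin\mathbb N\lambda_j$. So $F_k$ vanishes on this axis, and the $f_k$ with $k\ne j$ are local equations for it. Hence the largest of the $\|F_k\|$ is $\approx\|z\|$, and the second largest is $\approx e^{-s}$. This gives $D\approx u$ and $D'\approx s$.

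If $d_k\le D'$, then $\|F_k\|\ge c^{-1}e^{-\Lambda s}$. Close to $a$, the right side of \eqref{e:Fk} is then at most $2\delta\|F_k\|$. Thus $|\nabla d_k-e_k|\le2\delta/|\lambda_k|$.
\end{proof}

\subsection{A barrier and the mass near a singular point}

\begin{lemma}\label{L:barrier}
Let $1<p<\gamma(\Fc)$ and let $\eps$ be small in Lemma \ref{L:dk}. Near $a$ and outside $\Gamma$, there is a continuous leafwise superharmonic function $\mathcal G\approx D\,(D')^{p-1}$.
\end{lemma}

\begin{proof}
Choose $\theta$ with $\pi-\varkappa<\theta<\pi/p$, and let $\sigma:=\cos(p\theta/2)>0$. For $t_1,t_2\ge0$ write
$$\xi:=t_1e^{i\theta/2}+t_2e^{-i\theta/2}=re^{i\varphi},\qquad|\varphi|\le\theta/2,$$
and put $G(t_1,t_2):=\re\xi^p-\sigma|\xi|^p$. This function is symmetric, and $G\approx\min(t_1,t_2)\max(t_1,t_2)^{p-1}$. We denote its partial derivatives by indices. First,
$$G_1=pr^{p-1}\big[\cos((p-1)\varphi+\theta/2)-\sigma\cos(\varphi-\theta/2)\big]\ge0,$$
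since the first cosine is at least $\sigma$. By symmetry $G_2\ge0$.

The Hessian of $|\xi|^p$ has eigenvalue $p(p-1)r^{p-2}$ in the radial direction and $pr^{p-2}$ in the angular direction. The angular components of $e^{\pm i\theta/2}$ have opposite signs. Therefore
$$G_{12}\ge p(p-1)r^{p-2}\big[\cos((p-2)\varphi)-\sigma\big]\ge0.$$
Finally,
$$G_{11}+G_{22}-2\cos\theta\,G_{12}=\sin^2\theta\,\Delta_\xi G=-\sigma p^2\sin^2\theta\,r^{p-2}.$$

Consider a point outside $\Gamma$ and a pair $j\ne k$ for which $(d_j,d_k)=(D,D')$ at this point. We have $\Delta d_j,\Delta d_k\le0$ and $e_j\cdot e_k\le-\cos\theta$. The second derivatives of $G$ are $O(r^{p-2})$. So at this point, and hence near it,
$$\Delta\,G(d_j,d_k)\le G_{11}+G_{22}+2(e_j\cdot e_k)G_{12}+O(\eps r^{p-2})<0.$$
Since $G$ is symmetric and nondecreasing in each variable, $\mathcal G:=G(D,D')$ is locally the minimum of these finitely many superharmonic functions.
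\end{proof}

\begin{proposition}\label{P:local}
Let $T$ be a harmonic current and $1<p<\gamma(\Fc)$. There are a neighborhood $V$ of $a$ and a compact set $K\subset V\setminus\{a\}$ such that, for large $R$,
$$m\big(V\cap\{R\le u\le2R\}\big)\le cR\int_K\min(1,s/R)^{p-1}\,dm.$$
\end{proposition}

\begin{proof}
Let $V$ be a neighborhood on which the last two lemmas hold, and set $\mathcal G=\infty$ on $\Gamma$. Let $\phi(t):=t(6-t)$ for $t\le3$ and $\phi(t):=9$ for $t\ge3$. Choose $A$ with $A\mathcal G\ge9D^p$, and put
$$w:=\min\big(\phi(D/R),\ AR^{-p}\mathcal G\big).$$
This function is leafwise superharmonic on $V\setminus\{a\}$. It equals $\phi(D/R)$ where $D\ge R$. So it is constant near $a$, and $\Delta w\le-R^{-2}$ on $\{R<D<3R\}$ by Lemma \ref{L:dk}.

Fix a cut-off function $\psi\ge 0$ supported in $V$ and equal to $1$ near $a$. Let $K:=\supp d\psi$. Lemma \ref{L:stokes} gives
$$R^{-2}\,m\{R<D<3R\}\le-\int\psi\,\Delta w\,dm\le c\int_Kw\,dm.$$
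On $K$ the function $D$ is bounded, so $w\le cR^{-1}\min(1,s/R)^{p-1}$ there. Since $D\approx u$, the set $V\cap\{R\le u\le2R\}$ is covered by a bounded number of sets $\{R'<D<3R'\}$ with $R'\approx R$.
\end{proof}

\begin{corollary}\label{C:lelong}
If a harmonic current has no mass on invariant compact curves, then it has no mass on any leaf, and its Lelong numbers vanish on $E$.
\end{corollary}

\begin{proof}
Suppose that $T$ has mass on a leaf $L$. Its restriction to $L$ is a harmonic current $h[L]$, where $h$ is a positive harmonic function on $L$ itself. We claim that $h$ is constant. This is clear if $L$ is not hyperbolic. Otherwise $h\,dA_P$ is a finite stationary measure, so $h/(1+h)$ has the same mean at $\omega_0$ and at $\omega_1$. Since $\Eb_xh(\omega_1)=h(x)$, the strict Jensen inequality proves the claim.

So $[L]$ extends to a positive closed current on $X$. By Siu's theorem \cite{Siu}, the points where its Lelong number is at least $1$ form an analytic set of dimension at most one. This set contains $L$, contrary to the assumption.

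Hence $s<\infty$ almost everywhere. Proposition \ref{P:local} and dominated convergence give $m\{R\le u\le2R\}=o(R)$. We conclude by \eqref{e:lelong}.
\end{proof}

\section{Integrability of the holonomy cocycle}\label{S:int}

\subsection{Consequences of the absence of foliation cycles}

For a compact set $M\subset X$, let $\mathcal K(M)$ be the set of positive currents of bidimension $(1,1)$ and mass $1$ which are supported in $M$ and directed outside $E$. It is convex and compact.

\begin{lemma}[Sullivan \cite{Sul}]\label{L:sullivan}
If $M$ carries no foliation cycle, there is a smooth real $1$-form $\beta$ on $X$ such that $d\beta\ge g_X$ along the leaves at all points of $M\setminus E$.
\end{lemma}

\begin{proof}
The set $\mathcal K(M)$ does not meet the space of closed currents. By the Hahn--Banach theorem, some smooth real $2$-form is at least $1$ on $\mathcal K(M)$ and vanishes on all closed currents. It is exact by de Rham's theorem. Test it on Dirac currents tangent to the leaves.
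\end{proof}

In the rest of this section $M:=\supp T$ carries no foliation cycle. Let $\beta'$ be the smooth form on $X$, obtained from $\beta$ by the complex structure, with $*\beta'=\beta$ on leaves. For a large constant $A$ put
$$\vartheta:=A\beta'-d\log u.$$
By \eqref{e:u}, near $E$ we have $-\Delta\log u=u^{-2}|\nabla u|^2-u^{-1}\Delta u\ge c^{-1}u^{-2}$. Away from $E$ the term $A\,d\beta$ dominates. So on the leaves in $M$,
\begin{equation}\label{e:theta}
|\vartheta|\le c/u,\qquad d{*}\vartheta\ge c^{-1}u^{-2}\,dA.
\end{equation}
The next estimate is known for Brody hyperbolic foliations \cite{CL,DNS2}. We need it on $M$, with no assumption on the other leaves.

\begin{lemma}\label{L:rhou}
The leaves in $M$ are hyperbolic, and $\rho\approx u$ on them.
\end{lemma}

\begin{proof}
The metric $g_1:=u^{-2}g_0$ has negative curvature near $E$, so its curvature is bounded above. Let $f$ be a nonconstant holomorphic map from $\D$ to a leaf in $M$, and write $f^*g_1=w|d\zeta|^2$. Then $\Delta w\ge-c_1w^2$ for a uniform $c_1>0$.

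Let $a(r)$ and $\ell(r)$ be the area and the perimeter of $r\D$ for $f^*g_1$. Stokes' formula and \eqref{e:theta} give $a\le c\ell$. Also $\ell^2\le2\pi ra'$. Integrating $a'/a^2\geq 1/(cr)$ yields $a(r)\le c/|\log r|$.

We now use the Heinz mean value inequality \cite[\S4.3]{MS}: if $w\ge0$, $\Delta w\ge-c_1w^2$ and $\int_{r\D}w<\pi/(8c_1)$, then $w(0)\le8(\pi r^2)^{-1}\int_{r\D}w$. With a small fixed $r$, it gives $w(0)\le c$. So the leaf is hyperbolic. Taking for $f$ a universal covering, we get $\rho\le cu$. The reverse bound is in Lemma \ref{L:rho}.
\end{proof}

It follows that $|\nabla\log u|_P\le c$ on $M$. So along a leafwise path of Poincar\'e length at most $t$ starting at $x\in M\setminus E$,
\begin{equation}\label{e:length}
u\le u(x)e^{ct},\qquad\text{and the $g_0$-length of the path is at most }c\,u(x)e^{ct}.
\end{equation}

For $1\le r\le3/2$, the \emph{$r$-walk} is the radial walk in which $x_{k+1}$ is uniformly distributed in $B(x_k,r)$. We denote its law by $\Pb^r$. Let $[x,y]$ be the Poincar\'e geodesic in the universal cover, and put
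$$S_N(\Xi):=\sum_{k=0}^{N-1}\int_{[x_k,x_{k+1}]}\vartheta.$$
Note that $S_N(\overline\Xi)=-S_N(\Xi)$.

\begin{lemma}\label{L:drift}
There is $b>0$ such that $\Pb^r_x\{S_N\le bN\}\le e^{-bN}$ for all $x\in M\setminus E$, $N\ge1$ and $1\le r\le3/2$.
\end{lemma}

\begin{proof}
By \eqref{e:theta} and Lemma \ref{L:rhou}, $|\vartheta|_P\le c$ and $d{*}\vartheta\ge c^{-1}dA_P$. The mean of the radial component of $\vartheta$ on $\partial B(x,t)$ is
$$\frac1{2\pi\sinh t}\int_{B(x,t)}d{*}\vartheta\ \ge\ c^{-1}\tanh(t/2).$$
Integrating in $t$, we see that the increments of $S_N$ have conditional means bounded below by a positive constant. They are also bounded. The Azuma--Hoeffding inequality gives the result.
\end{proof}

\subsection{Shadowing of nearby leaves}

\begin{lemma}\label{L:shadow}
For every $0<\eps<1/10$ there is $c_\eps$ with the following property. Let $x\in M\setminus E$ and $x'\in M\cap\Sigma_x$, with $\delta:=\hat d(x,x')\le e^{-c_\eps u(x)}$. Transporting $x'$ by holonomy along $[x,y]$ defines a smooth map $\Pi:B(x,2)\to\widetilde L_{x'}$ with $\Pi(y)\in\Sigma_y$, and
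\begin{enumerate}
\item $\hat d(y,\Pi(y))\le\delta e^{cu(x)}$, where $c$ does not depend on $\eps$;
\item $\Pi$ changes Poincar\'e lengths by factors between $(1+\eps)^{-1}$ and $1+\eps$, and it maps an open subset of $B(x,1+\eps)$ diffeomorphically onto $B(x',1)$;
\item the integrals of $\vartheta$ on $[x,y]$ and on $[x',\Pi(y)]$ differ by at most $\eps$, for $y\in B(x,1+\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1: the map.} Fix any radius $r$. By \eqref{e:hol} and \eqref{e:length}, if $c_\eps$ is large in terms of $r$, then $\Pi$ is defined on $B(x,r)$ and moves points by at most
$$\delta':=\delta\exp\big(c\,u(x)e^{cr}\big).$$
For $r=2$ this is (1). In a flow box, $\Pi$ is the projection of one plaque to another along the smooth family $\Sigma_y$. So it is $O(\delta')$-close to the identity in the $C^1$ sense, and $\Pi^*g_0=(1+O(\delta'))g_0$. By increasing $c_\eps$ we can make $\delta'u(x)$ as small as we wish.

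{\bf Step 2: continuity of $\log\rho$.} We claim that for every $\eps'>0$ there is $c'$ such that
$$|\log\rho(x)-\log\rho(x')|\le\eps'\quad\text{for all } x,x'\in M\setminus E\text{ with }\hat d(x,x')\le e^{-c'u(x)}.$$
By symmetry, it suffices to bound $\rho(x)/\rho(x')$ from above. By Lemma \ref{L:rho}, we may slide $x'$ along its plaque and assume that $x'\in\Sigma_x$.

Identify both universal covers with $\D$, so that $x$ and $x'$ correspond to $0$. Then $B(x,r)$ is the disc of Euclidean radius $t=\tanh(r/2)$. On this disc $\Pi$ is $Q$-quasiregular, with $Q=1+O(\delta')$. The Schwarz lemma for quasiregular maps (Hersch--Pfluger, see \cite{LV}) states that
$$|\Pi(y)|\le4^{1-1/Q}\,(|y|/t)^{1/Q}.$$
Take $y$ at a small $g_0$-distance $\eta$ from $x$. By Lemma \ref{L:rho},
$$2|y|=(1+O(\eta))\frac{\eta}{\rho(x)},\qquad2|\Pi(y)|=(1+O(\eta+\delta'))\frac{\eta}{\rho(x')}.$$
Choose $r$ large and $\eta$ small. Then choose $c'$ so large that $\delta'\log(\rho(x)/\eta)$ is small, which is possible because $\rho\approx u$. The claim follows.

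{\bf Step 3: proof of (2) and (3).} Let $\eps'\le\eps$. By Steps 1 and 2, for large $c_\eps$ the map $\Pi$ changes Poincar\'e lengths on $B(x,2)$ by factors between $(1+\eps')^{-1}$ and $1+\eps'$. Lifting the geodesics issued from $x'$, we get an inverse branch of $\Pi$ on $B(x',2/(1+\eps'))$ which is $(1+\eps')$-Lipschitz. This proves (2).

For $y\in B(x,1+\eps)$, the curve $\Pi[x,y]$ stays in the domain of this branch, which maps it back to $[x,y]$. So its length is at most $(1+\eps')^2$ times the distance between its ends. Together with $[x',\Pi(y)]$, it therefore bounds a chain of Poincar\'e area $O(\sqrt{\eps'})$. Since $|d\beta'|\le ce^{-2u}dA\le c\,dA_P$, the integrals of $\beta'$ on these two curves differ by $O(\sqrt{\eps'})$. Its integrals on $[x,y]$ and on $\Pi[x,y]$ differ by $O(\delta'u(x))$. The exact part of $\vartheta$ contributes $O(\delta')$. Taking $\eps'$ small gives (3).
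\end{proof}

\subsection{Concentration along the separatrices}

The following proposition is the main step. We normalize $\|\mu\|=1$ and use the notation $a,\Gamma,s$ of Section \ref{S:local}.

\begin{proposition}\label{P:global}
Assume that $\mu\{u>R\}=O(R^{-q})$ for some $q>0$. Then for every compact set $K$ in a small punctured neighborhood of $a$,
$$m\big(K\cap\{s>R\}\big)=O\big(R^{-q}(\log R)^{3q+2}\big).$$
\end{proposition}

\begin{proof}
Each punctured axis is contained in $M$ or disjoint from it. So there is a compact piece $Y$ of $(\Gamma\cap M)\setminus\{a\}$ such that, for large $R$ and $r:=ce^{-R}$,
$$K\cap M\cap\{s>R\}\subset Z:=\bigcup_{x\in Y}\Sigma_x(r).$$
On $Z$, the measures $m$, $\mu$ and $\int_YT|_{\Sigma_x}\,dA(x)$ are comparable. We will bound $\mu(Z)$. Put
$$N:=\lceil(\log R)^2\rceil,\qquad U:=R/(\log R)^3.$$
Fix $0<\eps<\min(b,1/10)$ so small that
\begin{equation}\label{e:eps}
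(1+\eps)^2\,\frac{\operatorname{area}_PB(x,1+\eps)}{\operatorname{area}_PB(x,1)}\le e^{b/2}.
\end{equation}

{\bf Step 1: time reversal.} By stationarity, $\mu(Z)=\Pb^1\{x_N\in Z\}$. Lemma \ref{L:drift} gives
$$\mu(Z)\le(N+1)\,\mu\{u>U\}+e^{-bN}+\Pb^1\big\{x_N\in Z,\ S_N>bN,\ \max_ku(x_k)\le U\big\}.$$
The first two terms have the required size. By \eqref{e:rev}, the third is equal to
$$\int_Z\Eb^1_y[J\,\mathbf 1_{\mathcal A}]\,d\mu(y),\qquad\text{where}\quad\mathcal A:=\{S_N<-bN,\ \max_ku(x_k)\le U\}.$$
So it suffices to prove that, for each $x\in Y$,
\begin{equation}\label{e:goal}
\int_{\Sigma_x(r)}\Eb^1_y[J\,\mathbf 1_{\mathcal A}]\;dT|_{\Sigma_x}(y)\le ce^{-bN/2}.
\end{equation}

{\bf Step 2: comparison with one leaf.} Call a chain $\Xi=(x_0,\dots,x_N)$ in $\widetilde L_x$ \emph{admissible} if $x_0=x$, its steps are shorter than $1+\eps$, and $u(x_k)\le U+1$ for all $k$. For $y\in\Sigma_x(r)\cap M$ define its \emph{shadow} $\Xi^y=(y_0,\dots,y_N)$ by $y_0:=y$ and $y_{k+1}:=\Pi(x_{k+1})$, where $\Pi$ is the map of Lemma \ref{L:shadow} for the pair $(x_k,y_k)$. The lemma applies at every step. Indeed $NU=o(R)$, so for large $R$
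$$\hat d(x_k,y_k)\le re^{ck(U+1)}\le e^{-c_\eps(U+1)}.$$

By Lemma \ref{L:shadow}(1),(2) and induction, every trajectory in $\mathcal A$ of the $1$-walk from $y$ is the shadow of an admissible chain $\Xi$. By Lemma \ref{L:shadow}(3), this chain satisfies $S_N(\Xi)\le-bN+\eps N\le0$. We change variables one step at a time. Each Jacobian is at most $(1+\eps)^2$, so \eqref{e:eps} gives
\begin{equation}\label{e:compare}
\Eb^1_y[J\,\mathbf 1_{\mathcal A}]\le e^{bN/2}\;\Eb_x^{1+\eps}\big[J(\Xi^y)\,\mathbf 1_{\{\Xi\text{ admissible},\ S_N(\Xi)\le0\}}\big].
\end{equation}

{\bf Step 3: integration on the transversal.} On the right side of \eqref{e:compare}, only $J(\Xi^y)$ depends on $y$. For a fixed admissible $\Xi$, the map $y\mapsto y_N$ is the holonomy along the broken geodesic through the $x_k$. It is injective, takes values in $\Sigma_{x_N}$, and has Jacobian $J(\Xi^y)$. So by \eqref{e:weak},
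$$\int_{\Sigma_x(r)}J(\Xi^y)\,dT|_{\Sigma_x}(y)\le T|_{\Sigma_{x_N}}(\Sigma_{x_N})\le c.$$
By Fubini's theorem and Lemma \ref{L:drift}, the left side of \eqref{e:goal} is at most
$$ce^{bN/2}\,\Pb_x^{1+\eps}\{S_N\le0\}\le ce^{-bN/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem A]
The leaves in $M$ are hyperbolic by Lemma \ref{L:rhou}. Suppose that $\mu\{u>R\}=O(R^{-q})$. By \eqref{e:weak} this is true for $q=1$. Let $1<p<\min(\gamma(\Fc),q+1)$. At each singular point, Proposition \ref{P:global} gives $\int_Ks^{p-1}dm<\infty$. Proposition \ref{P:local} then gives $m\{R\le u\le2R\}=O(R^{2-p})$. Since $\mu\approx u^{-2}m$, we obtain $\mu\{u>R\}=O(R^{-p})$. After finitely many repetitions we reach any given $p<\gamma(\Fc)$. This proves \eqref{e:moment}.

Let $\varrho$ be the largest Poincar\'e distance from $\omega_0$ reached in the universal cover during the time interval $[0,1]$. It has Gaussian tails, and its law does not depend on $\omega_0$. The cocycle depends only on the homotopy class of the path. So \eqref{e:hol} and \eqref{e:length} give
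$$\sup_{t\le1}\log^+\|\Hc(\omega,t)^{\pm1}\|\le c\,u(\omega_0)\,e^{c\varrho},$$
and this is in $L^p$ for $p<\gamma(\Fc)$. If $T$ is extremal, the process is ergodic and Oseledets' theorem provides the exponents.

Finally, let $n=2$ and suppose that $\gamma:=\gamma(\Fc)<\infty$ is attained at $a\in M$. Then $\lambda_1/\lambda_2$ is not real, and $v$ is linearizable by Poincar\'e's theorem. In a bidisc minus the axes, the leaves are parametrized by the time $\zeta$ in the sector
$$\{\re\lambda_1\zeta<0,\ \re\lambda_2\zeta<0\},$$
whose angle is $\pi/\gamma$. By Corollary \ref{C:lelong}, $T$ has no mass on the axes. So it is an average of these leaves, weighted by positive harmonic functions $h_\alpha$, with respect to a nonzero measure \cite[Appendix C]{DNS3}.

Map the sector to a half-plane by a power of exponent $\gamma$ and apply Harnack's inequality. For $\zeta$ in the middle half of the sector with $|\zeta|\ge1$, we get $h_\alpha(\zeta)\ge c_\alpha|\zeta|^{-\gamma}$ with $c_\alpha>0$. In this region $u\approx|\zeta|$, so $\int u^{\gamma-2}h_\alpha\,dA=\infty$. Hence $\int u^\gamma d\mu\approx\int u^{\gamma-2}dm=\infty$.
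\end{proof}

\begin{remark}
Loray and Rebelo \cite{LR} constructed open sets of foliations of $\mathbb P^2$ with all leaves dense. For these $\supp T=\mathbb P^2$, so the last assertion of Theorem A applies to their generic members.

At a linearizable node in $\supp T$, the bound \eqref{e:moment} fails already for $p=1$. Indeed, let $v=\sum\lambda_jz_j\partial_j$ with all $\lambda_j>0$. On each leaf, $D:=\min_j(-\lambda_j^{-1}\log|z_j|)$ equals $-\re\zeta$ up to a constant. Lemma \ref{L:stokes} gives $\int\phi''(D)\,dm=0$ for test functions $\phi$ on a half-line. So $D_*m$ has a nonzero affine density there, and $\int u^{-1}dm=\infty$. If $\supp T$ carries no foliation cycle, Lemma \ref{L:rhou}, which uses only non-degeneracy, turns this into $\int u\,d\mu=\infty$. For Lelong numbers at nodes on surfaces, see \cite{C1}.
\end{remark}

\section{Cohomological formulas for the exponents and the Poincar\'e mass}\label{S:coh}

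\begin{lemma}\label{L:limit}
Let $T$ be as in Theorem B, with $\|\mu\|=1$. Let $\eta$ be a Borel leafwise $1$-form which is smooth and closed on almost every leaf. Assume that $|\eta|$ is bounded and that $d{*}\eta=f\,dA$ with $f\in L^1(m)$. Then
$$\frac1t\int_{\omega|_{[0,t]}}\eta\longrightarrow\int f\,dm\qquad\text{in probability.}$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e:depth}
\Pb\Big\{\sup_{\tau\le t}u(\omega_\tau)\ge2t\Big\}\longrightarrow0.
\end{equation}
Let $\phi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $w:=\phi(u/t)$. Since $\Delta u\le0$ near $E$, we have $\Delta w\le ct^{-2}\mathbf 1_{\{u\le2t\}}$ for large $t$. Apply It\^o's formula to $w$, stopped at time $t$ or when $u\geq 2t$ for the first time. By stationarity and the identity $\Delta_Pw\,d\mu=\Delta w\,dm$, the probability in \eqref{e:depth} is at most
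$$\int w\,d\mu+t\int(\Delta w)^+dm\le\mu\{u>t\}+ct^{-1}m\{u\le2t\}.$$
This tends to $0$ by \eqref{e:lelong}.

Using \eqref{e:lelong} again,
$$\Eb\int_0^t(\rho^2\mathbf 1_{\{u\le2t\}})(\omega_\tau)\,d\tau=t\,m\{u\le2t\}=o(t^2).$$
With \eqref{e:depth}, this shows that $t^{-2}\int_0^t\rho^2(\omega_\tau)\,d\tau\to0$ in probability.

Now apply It\^o's formula to a primitive of $\eta$ on the universal cover:
$$\int_{\omega|_{[0,t]}}\eta=\int_0^t(\rho^2f)(\omega_\tau)\,d\tau+\mathcal M_t.$$
Here $\mathcal M$ is a continuous local martingale with $\langle\mathcal M\rangle_t\le c\int_0^t\rho^2(\omega_\tau)\,d\tau$. For all $\eps,\delta>0$,
$$\Pb\{|\mathcal M_t|>\eps t\}\le\Pb\{\langle\mathcal M\rangle_t>\delta t^2\}+\delta/\eps^2.$$
So $\mathcal M_t/t\to0$ in probability. Since $\rho^2f\in L^1(\mu)$, Birkhoff's theorem applies to the other term.
\end{proof}

\begin{proof}[Proof of Theorem B]
The assertion about (a) is Corollary \ref{C:lelong}. If (b) fails, then by extremality almost no leaf is hyperbolic. In that case $h$ is constant on almost every leaf, and $T$ is closed. Now assume (a) and (b), and normalize $\|\mu\|=1$.

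Let $\kappa_0$ be the curvature of $g_0$. Then $\kappa_0\,dA$ is $2\pi$ times the restriction to the leaves of the Chern form of $(\Tan(\Fc),g_0)$. Since $g_P$ has curvature $-1$,
$$\Delta\log\rho=-\rho^{-2}-\kappa_0.$$
By Lemma \ref{L:rho}, we may apply Lemma \ref{L:limit} to $\eta=d\log\rho$. The limit is $-\|\mu\|+2\pi c_1(\Cotan(\Fc))\cdot T$. On the other hand, $t^{-1}(\log\rho(\omega_t)-\log\rho(\omega_0))$ tends to $0$ in probability by stationarity. This proves the mass formula.

The metrics $g_X$ and $g_0$ induce a smooth metric $\|\cdot\|_*$ on $\det\Tan(X)\otimes\Cotan(\Fc)$. Let $\Theta$ be its Chern form. On $X\setminus E$ we have $\|\cdot\|_*\approx e^{-u}\|\cdot\|$, where $\|\cdot\|$ is the metric induced by $g_X$ on $\det\Nor(\Fc)$. On a plaque, let $\xi$ be a nonzero holonomy-invariant section of $\det\Nor(\Fc)$. It is holomorphic and unique up to a constant. So $\eta:=d\log\|\xi\|_*$ is a well-defined closed leafwise form, and
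\begin{equation}\label{e:eta}
d{*}\eta=-2\pi\Theta\quad\text{on the leaves.}
\end{equation}
Near $E$, Liouville's formula gives $\eta=\re\big((\operatorname{tr}Dv)\,d\zeta\big)$, so $|\eta|$ is bounded. Moreover,
$$\log|\det\Hc(\omega,t)|=\int_{\omega|_{[0,t]}}\eta+u(\omega_t)-u(\omega_0)+O(1).$$
By Lemma \ref{L:limit} and stationarity, this quantity divided by $t$ tends in probability to $-2\pi c_1(\Nor(\Fc))\cdot T$. Together with the mass formula, this is \eqref{e:sum}.

In the situation of Theorem A, the support of $T$ contains no invariant compact curve. So (a) and (b) hold, and the limit is the sum of the exponents.
\end{proof}

\begin{lemma}\label{L:closed}
If $T$ is a foliation cycle whose Lelong numbers vanish on $E$, then $c_1(\Nor(\Fc))\cdot T=0$.
\end{lemma}

\begin{proof}
Let $\phi$ be as in the proof of Lemma \ref{L:limit} and put $\psi_R:=1-\phi(u/R)$. By \eqref{e:eta} and Stokes' formula,
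$$2\pi\,|\langle T,\psi_R\Theta\rangle|=|\langle T,d\psi_R\wedge*\eta\rangle|\le cR^{-1}m\{u\le2R\}.$$
Let $R\to\infty$ and use \eqref{e:lelong}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Pn}]
Here $\Cotan(\Fc)=\mathcal O(d-1)$ and $\det\Nor(\Fc)=\mathcal O(d+n)$. The second bundle is ample, so Corollary \ref{C:lelong} and Lemma \ref{L:closed} rule out foliation cycles. (For hyperbolic singularities this fact is due to Brunella \cite{Bru}.) Now apply Theorems A and B.
\end{proof}

\section{Negative Lyapunov exponents}\label{S:neg}

\begin{proposition}\label{P:entropy}
Let $T$ be an extremal harmonic current. Assume that the leaves in $\supp T$ are hyperbolic with $\rho\approx u$, and that $u\in L^1(\mu)$. Then
$$\mathsf h(T)\le(2n-2)\max(0,-\chi_{n-1}).$$
\end{proposition}

\begin{proof}
The assumptions give \eqref{e:length}, so the exponents exist as in the proof of Theorem A. Normalize $\|\mu\|=1$, let $k:=2n-2$ and fix $0<\eps<1$.

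{\bf Step 1: a doubling estimate.} Choose a Borel partition of $X\setminus E$ subordinate to the boxes of half size. If $x$ lies in the piece attached to $U_i$ and has transversal coordinate $\alpha$, let $b_r(x)$ be the $\nu_i$-measure of $\{\alpha'\in\B:\|\alpha'-\alpha\|<r\}$. Cut $\mathbb R^k$ into cubes of diameter $r/2$ and use $\|\nu_i\|\le c$. For $r\le1\le\Lambda$ this gives
$$\int\frac{d\nu_i}{b_r}\le cr^{-k},\qquad\int\frac{b_{\Lambda r}}{b_r}\,d\nu_i\le c\Lambda^k.$$
Define
$$W_r:=\frac{r^k}{b_r}+\sum_{j\ge0}2^{-(k+\eps)j}\,\frac{b_{2^jr}}{b_r}\ \ge1.$$
The projection of $\mu|_{U_i}$ to $\B$ is at most $c(\inf_{U_i}u)^{-2}\nu_i$, and these factors are summable in $i$. So $\int W_r\,d\mu\le c_\eps$, uniformly in $r$. In particular $\log b_r\in L^1(\mu)$. For every $\Lambda\ge1$,
\begin{equation}\label{e:double}
\log(b_{\Lambda r}/b_r)\le(k+\eps)\log(2\Lambda)+\log W_r.
\end{equation}

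{\bf Step 2: transport of small balls.} Fix $t$ and put
$$Z_r:=\log b_r(\omega_t)-\log b_r(\omega_0)-\log W_r(\omega_0).$$
By stationarity and Jensen's inequality, $\Eb Z_r\ge-\log c_\eps$.

Let $\ell$ be one plus the $g_0$-length of the Poincar\'e geodesic homotopic to $\omega|_{[0,t]}$. It is integrable by \eqref{e:length}. Let $g$ be the holonomy along the reversed path, written in the transversal coordinates of the boxes attached to $\omega_t$ and $\omega_0$. By \eqref{e:hol} and Harnack's inequality, on the ball of radius $e^{-2c\ell}$ this map is $e^{c\ell}$-Lipschitz and has Jacobian at least $e^{-c\ell}$ for the measures $\nu_i$.

If $r\le e^{-2c\ell}$, it follows that $b_r(\omega_t)\le e^{c\ell}\,b_{e^{c\ell}r}(\omega_0)$, and we use \eqref{e:double}. If $r>e^{-2c\ell}$, we use $b_r\le c$ and $b_rW_r\ge r^k$. In both cases $Z_r\le c'\ell$, with $c'$ independent of $r$.

Only countably many holonomy maps occur. So by the Besicovitch differentiation theorem the following holds almost surely: as $r\to0$, the measure of the image under $g$ of the $r$-ball around $\omega_t$, divided by $b_r(\omega_t)$, tends to the Jacobian of $g$. This Jacobian is $\approx J(\omega|_{[0,t]})^{-1}$. For small $r$, the image lies in the ball of radius $2\|Dg\|r$ around $\omega_0$. By \eqref{e:double},
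$$\limsup_{r\to0}Z_r\le\log J(\omega|_{[0,t]})+(k+\eps)\log^+\|Dg\|+c,$$
with $c$ independent of $t$. Fatou's lemma and \eqref{e:entropy} now give
$$t\,\mathsf h(T)\le(k+\eps)\,\Eb\log^+\|Dg\|+c+\log c_\eps.$$

We have $\log\|Dg\|\le\log\|\Hc(\omega,t)^{-1}\|+u(\omega_0)+c$. By Kingman's theorem, $t^{-1}\log\|\Hc(\omega,t)^{-1}\|$ tends to $-\chi_{n-1}$ in $L^1$. Divide by $t$, let $t\to\infty$, and then let $\eps\to0$.
\end{proof}

The next argument is a version, valid in all dimensions, of those in \cite{DK,DDK1}.

\begin{proposition}\label{P:positive}
If $\Fc$ has no foliation cycle, some extremal harmonic current $T$ satisfies $c_1(\Nor(\Fc))\cdot T>0$.
\end{proposition}

\begin{proof}
Suppose not. By the Krein--Milman theorem, $c_1(\Nor(\Fc))\cdot T\le0$ for every harmonic current. Let $\Theta_0$ be a Chern form of $\det\Nor(\Fc)$. The minimax theorem, with $f$ ranging over smooth real functions, gives
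$$\inf_f\ \sup_{S\in\mathcal K(X)}\langle S,\Theta_0+dd^cf\rangle=\sup_{S\in\mathcal K(X)}\ \inf_f\,\langle S,\Theta_0+dd^cf\rangle\le0.$$
So for each $\eps>0$ there is a smooth metric on $\det\Nor(\Fc)$ whose Chern form satisfies $\Theta\le\eps g_X$ along the leaves.

Let $\Omega$ be a local holomorphic volume form and $v$ a local generator of $\Fc$. Then $\Omega\otimes v$ is a frame of the dual of $\det\Nor(\Fc)$, and
$$S:=i^{(n-1)^2}\,\|\Omega\otimes v\|^{-2}\;\iota_v\Omega\wedge\overline{\iota_v\Omega}$$
is a smooth positive directed form defined on all of $X$. In a flow box, $S$ is $e^\varphi$ times the Euclidean volume form of the transversal, and $i\partial\bar\partial\varphi=-2\pi\Theta$. Let $\tau$ be the restriction of $\partial\varphi$ to the leaves. On $X\setminus E$,
$$dS=(\tau+\bar\tau)\wedge S,\qquad i\partial\bar\partial S=(i\tau\wedge\bar\tau-2\pi\Theta)\wedge S.$$
Put $\|S\|:=\int g_X\wedge S>0$. Since $\int_Xi\partial\bar\partial S=0$, we get $\int i\tau\wedge\bar\tau\wedge S\le2\pi\eps\|S\|$.

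Let $\beta$ be the form of Lemma \ref{L:sullivan} for $M=X$. By Stokes' formula and the Cauchy--Schwarz inequality,
$$\|S\|\le\int d\beta\wedge S=\int\beta\wedge(\tau+\bar\tau)\wedge S\le c\sqrt\eps\,\|S\|,$$
where $c$ depends only on $\beta$. This is impossible for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem C]
(1) Lemma \ref{L:rhou} and Theorem A give the assumptions of Proposition \ref{P:entropy}. The current $T$ is not closed, so $\mathsf h(T)>0$.

(2) Combine Proposition \ref{P:positive} with Theorems A and B.

(3) Let $C$ be a compact curve of genus at least $2$, and let $\pi_1(C)$ act on $\mathbb P^1$ as a Fuchsian group. It then acts on the total space of $K_{\mathbb P^1}^{\otimes2}$, and on the Hirzebruch surface which compactifies it. Let $(X,\Fc)$ be the suspension of the latter action over $C$. As an iterated projective bundle over $C$, the threefold $X$ is projective. A foliation cycle would give an invariant probability measure on $\mathbb P^1$, so there is none.

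The zero section defines an invariant surface in $X$, namely the suspension of $\mathbb P^1$. Take an extremal harmonic current on this surface. By (1), its exponent $\chi$ inside the surface is negative. The normal bundle of the zero section is equivariantly isomorphic to $\Tan(\mathbb P^1)^{\otimes(-2)}$. So the exponents in $X$ are $-2\chi$ and $\chi$, and their sum $-\chi$ is positive.
\end{proof}

\begin{remark}
Under the assumptions of Theorem \ref{T:N}, we have $\rho\approx u$ by \cite{DNS2} and $u\in L^1(\mu)$ by \cite{N1}. Proposition \ref{P:entropy}, Corollary \ref{C:lelong} and Lemma \ref{L:closed} then determine the sign even when $\Fc$ has foliation cycles: $\chi(T)=0$ if $T$ is closed, and $\chi(T)<0$ otherwise.
\end{remark}

\begin{remark}\label{R:open}
Two questions are left open. First, suppose that $\supp T$ carries a foliation cycle, while $T$ has no mass on invariant curves. For $n\ge3$ we do not know whether the cocycle is integrable. In that case we only obtain the convergence in probability of Theorem B. Second, for a generic foliation of $\mathbb P^n$ with $n\ge3$, we do not know the sign of the largest exponent $\chi_1$.
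\end{remark}

\end{document}
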